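\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ham}{\mathcal H}
\newcommand{\Rin}{R_{\rm in}}
\newcommand{\Rout}{R_{\rm out}}
\newcommand{\topic}[1]{\paragraph{\textmd{\emph{#1}}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title{Global regularity and blow-up for Kirchhoff equations\\ with strong damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study strictly hyperbolic Kirchhoff equations whose friction term contains the power $A^\sigma$ of the elastic operator. For $\sigma<1/2$, global regular solutions were known for small data. We show that the critical exponent for large data is $\sigma=1/4$.

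If $1/4\le\sigma\le1/2$ and the nonlinearity is locally Lipschitz, all data in the energy space give a global solution, which is continuous in that space and smooth for positive times. H\"older nonlinearities are treated as well.

If $\sigma<1/4$, we construct Gevrey solutions that blow up in finite time. The nonlinearity is a positive rational function, there is no external force, and $A$ can be the Dirichlet Laplacian of any bounded domain. The undamped equation is included. We also find the Gevrey exponent that separates regularity from blow-up.

\medskip
\noindent\textbf{Mathematics Subject Classification 2020:} 35L72, 35L90, 35B44, 35B65.
\end{abstract}

\section{Introduction}

Let $A$ be a nonnegative self-adjoint operator on a separable real Hilbert space $H$ with norm $|\cdot|$. This paper concerns the Cauchy problem
\begin{equation}\label{eq}
u''+2\delta A^\sigma u'+m\left(|A^{1/2}u|^2\right)Au=0,\qquad u(0)=u_0,\quad u'(0)=u_1,
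\end{equation}
where $\delta\ge0$, $\sigma\ge0$, and $m$ is a continuous function satisfying the strict hyperbolicity condition
\begin{equation}\label{sh}
m(x)\ge\mu_1>0\qquad\forall x\ge0.
\end{equation}
We set $V_\alpha:=D(A^{\alpha+1/2})\times D(A^\alpha)$, so that $V_0$ is the energy space. We ask how strong the damping must be to keep all solutions regular, whatever their size. We begin with the earlier work on this question.

\topic{The undamped equation}
For $\delta=0$ and locally Lipschitz $m$, the problem is locally well-posed in $V_{1/4}$ (see \cite{bernstein,ap}). Solutions are global for analytic and quasi-analytic data \cite{bernstein,nishihara,gg:qa}, for lacunary data \cite{gg:gap}, and for Pohozaev's nonlinearity \cite{poho,ckv}. Whether all smooth solutions are global for a general smooth $m$ is a long-standing question.

The closest result in the negative direction is due to Ghisi and Gobbino. In \cite{gg:road} they showed that a heteroclinic connection between two simple modes, repeated at higher and higher frequencies, yields blow-up for the equation \emph{with a smooth external force}. In the recent preprint \cite{gg:bill} they constructed such a connection for a smooth positive $m$, starting from an elliptic billiard with refraction. To our knowledge no example without a force was known.

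\topic{Equations with strong damping}
Nishihara \cite{nishihara:strong} proved global existence for $\sigma=1$. Medeiros and Milla Miranda \cite{mm} obtained global weak solutions for every $\sigma\in(0,1]$, with uniqueness for $\sigma\ge1/2$. For $\sigma<1/2$, weak solutions with large data were not known to be regular, or even continuous in $V_0$.

Ghisi and Gobbino \cite{gg:strong} proved that for $\sigma>1/2$ all data in $V_0$ give a global solution which is continuous in $V_0$, even without \eqref{sh}. For $0<\sigma\le1/2$ they proved local existence in suitable spaces $V_\alpha$, and global existence for \emph{small} data (Theorem~\ref{thmA} below).

We determine when this smallness can be removed. For locally Lipschitz nonlinearities the answer is as follows.
\begin{itemize}
\item If $1/4\le\sigma\le1/2$, no smallness is needed, and the data can be taken in the energy space (Theorem~\ref{thm:reg}).
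\item If $\sigma<1/4$, large solutions can blow up, even for real analytic $m$ and Gevrey data (Theorem~\ref{thm:blow}). The case $\delta=0$ answers the question above in the negative.
\end{itemize}

\topic{Overview of the technique}
The exponent $1/4$ has a simple heuristic explanation. Energy placed at frequency $\lambda$ is dissipated in a time of order $\lambda^{-2\sigma}$. In that time parametric resonance can amplify a comparable frequency by a factor of at most $\exp(C\lambda^{1-2\sigma})$. On the other hand, in a time of order one the damping reduces that frequency by a factor $\exp(-C\lambda^{2\sigma})$. The two effects balance when $1-2\sigma=2\sigma$.

To prove regularity, we use the dissipation to bound the $L^1$ continuity modulus of the coefficient $m(|A^{1/2}u(t)|^2)$. We insert this bound in the approximated energies of Colombini, De Giorgi and Spagnolo \cite{dgcs}, in the damped form used in \cite{gg:lin,gg:strong}.

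To prove blow-up, we pass the energy along a sequence of simple modes. This scenario comes from \cite{gg:road}. The idea of solving a singular model with a fast inner and a slow outer region, and smoothing it afterwards, appears in \cite{gg:bill}. We use no result from these two papers. Without a force, every mode is present at all times and must be kept small outside its turn. To achieve this we use a different model, with piecewise constant $m$ and a \emph{large} ratio between consecutive frequencies. The pieces of the orbit are then joined exactly by Brouwer's theorem, in the spirit of covering relations \cite{zg}.

\topic{Conclusions}
The threshold $1/4$ is sharp in the class of Lipschitz nonlinearities, and in the class of analytic ones. Three questions are not settled here. Our counterexample has a decreasing $m$, and says nothing about $m(x)=1+x$. For $\beta$-H\"older nonlinearities we prove regularity when $\sigma\ge1/(2+2\beta)$, and we do not know whether this is sharp for $\beta<1$. Finally, for $\sigma<1/2$ our uniqueness result needs data slightly better than $V_0$.

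\topic{Structure of the paper}
Section~\ref{sec:statements} contains the statements, and section~\ref{sec:apriori} the estimates on weak solutions. In section~\ref{sec:three} we study a system with three modes. In section~\ref{sec:cascade} we use it to build cascades of any finite length. Section~\ref{sec:proofs} completes the proofs.

\section{Notation and statement of main results}\label{sec:statements}

\topic{Functional spaces}
As in \cite{gg:strong}, we assume that $H$ has an orthonormal basis $\{e_k\}$ with $Ae_k=\lambda_k^2e_k$ and $\lambda_k\ge0$. We describe a pair $(u,u')\in V_0$ through
\[
z_k=(q_k,p_k):=\left(\lambda_k\langle u,e_k\rangle,\langle u',e_k\rangle\right).
\]
Thus $|A^\alpha u'|^2+|A^{\alpha+1/2}u|^2=\sum\lambda_k^{4\alpha}|z_k|^2$. The Gevrey space $\mathcal G_\theta$, of order $1/\theta$, consists of the pairs in $V_0$ such that $\sum\exp(r\lambda_k^\theta)|z_k|^2<+\infty$ for some $r>0$.

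We say that $m$ is of class $C^{0,\beta}$, with $\beta\in(0,1]$, if it is locally $\beta$-H\"older continuous. For $\beta=0$ this just means that $m$ is continuous.

\topic{Notions of solution}
In components, \eqref{eq} reads
\begin{equation}\label{sys}
q_k'=\lambda_kp_k,\qquad p_k'=-\lambda_kc\,q_k-2\delta\lambda_k^{2\sigma}p_k,\qquad c:=m(x),\quad x:=\sum_kq_k^2.
\end{equation}
A \emph{weak solution} is a function $u$ such that $(u,u')$ is weakly continuous in $V_0$, takes the initial data, and satisfies \eqref{sys} in integral form. Set $M(x):=\int_0^xm$ and $\Ham:=|u'|^2+M(x)$. A weak solution is \emph{admissible} if for every $t$
\begin{equation}\label{en}
\Ham(t)+4\delta\int_0^t|A^{\sigma/2}u'(s)|^2\,ds\le\Ham(0).
\end{equation}
It is \emph{regular} if equality holds in \eqref{en}, and $(u,u')$ is continuous in $V_0$ for $t\ge0$ and in every $V_\alpha$ for $t>0$.

\topic{Main results}
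The result that we improve is the following.

\begin{thmbibl}[{\cite[Theorem 2.2 and Remark 2.3]{gg:strong}}]\label{thmA}
Let $\delta>0$ and $\sigma\in(0,1/2]$. Let $m$ be of class $C^{0,\beta}$ and satisfy \eqref{sh}, and let $\alpha\in[0,1/4)$ satisfy $4\alpha\beta\ge1-2\sigma$. Then for all $(u_0,u_1)\in V_\alpha$ problem \eqref{eq} has a local solution with $(u,u')$ continuous in $V_\alpha$. If the data are small enough in $V_\alpha$, it has a global solution with this property.
\end{thmbibl}

\begin{thm}[Global regularity for large data]\label{thm:reg}
Let $\delta>0$ and $\sigma\in(0,1/2]$. Let $m$ be of class $C^{0,\beta}$ and satisfy \eqref{sh}, and let $(u_0,u_1)\in V_0$. Then problem \eqref{eq} has a global admissible solution, and the following statements hold.
\begin{enumerate}
\item[(1)] \emph{(Energy data)} If $2\sigma(1+\beta)\ge1$, every global admissible solution is regular. This covers $\sigma\ge1/4$ for locally Lipschitz $m$, and $\sigma=1/2$ for continuous $m$.
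\item[(2)] \emph{(Gevrey data)} If $2\sigma(1+\beta)<1$, the same is true provided that $(u_0,u_1)\in\mathcal G_{1-2\sigma\beta}$.
\item[(3)] \emph{(Uniqueness)} If $\beta=1$ and $(u_0,u_1)\in V_{(1-2\sigma)/4}$, then in both cases the admissible solution is unique.
\end{enumerate}
\end{thm}

The existence of admissible solutions goes back to \cite{mm}. We include its short proof for completeness.

\begin{thm}[Blow-up]\label{thm:blow}
For every $\theta\in[1/2,1)$ there exist $\ep\in(0,1)$ and a positive integer $n$ such that
\begin{equation}\label{mn}
m(x)=m_n(x):=\ep^2+\frac{\ep^{-2}-\ep^2}{1+x^n}
\end{equation}
has the following property. Assume that $A$ has a sequence of eigenvalues which tends to $+\infty$ and whose consecutive ratios tend to $1$. Let $\delta\ge0$ and $0\le2\sigma<1-\theta$.

Then there exist $(u_0,u_1)\in\mathcal G_\theta$, a time $T\in(0,1]$, and a regular solution $u$ of \eqref{eq} in $[0,T)$ such that
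\begin{enumerate}
\item[(1)] $(u(t),u'(t))\in\mathcal G_\theta$ for every $t\in[0,T)$;
\item[(2)] $(u(t),u'(t))$ has no limit in $V_0$ as $t\to T^-$, and
\[
\lim_{t\to T^-}\left(|A^\alpha u'(t)|^2+|A^{\alpha+1/2}u(t)|^2\right)=+\infty\qquad\forall\alpha>0;
\]
\item[(3)] every admissible solution with these data coincides with $u$ where both are defined. In particular, no global admissible solution is continuous in $V_0$.
\end{enumerate}
\end{thm}

\begin{cor}[The smallness assumption]\label{cor}
In Theorem~\ref{thmA}, smallness can be dropped if $2\sigma(1+\beta)\ge1$. It cannot be dropped if $\sigma<1/4$, even for real analytic $m$.
\end{cor}

\begin{rmk}
By Weyl's law, Theorem~\ref{thm:blow} applies to the Dirichlet Laplacian of every bounded domain, and in particular to the string. With $\theta=1/2$, a single nonlinearity works for all $\delta\ge0$ and all $\sigma<1/4$.
\end{rmk}

\begin{rmk}
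For $\delta>0$, $0<\sigma<1/4$ and locally Lipschitz $m$, the two theorems give the exact Gevrey threshold. Data in $\mathcal G_{1-2\sigma}$ always produce a global regular solution, while for every $\theta<1-2\sigma$ data in $\mathcal G_\theta$ may blow up. For $\delta=0$ we obtain blow-up in each Gevrey class of order greater than one, with $m$ depending on the order.
\end{rmk}

\section{A priori estimates for weak solutions}\label{sec:apriori}

In this section $\sigma\in[0,1/2]$, condition \eqref{sh} holds, and we agree that $\sigma=0$ when $\delta=0$. We work in a bounded time interval. The positive constants $C$ and $\kappa$ may depend on its length, on $m$, $\delta$, $\sigma$, and on a bound for $\sum|z_k|^2$, but never on the frequencies. For admissible solutions this bound follows from \eqref{en}, because $M(x)\ge\mu_1x$.

\subsection{Dissipation versus amplification}

Since $(|z_k|^2)'\le\lambda_k(1+c)|z_k|^2$, every weak solution satisfies
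\begin{equation}\label{low}
|z_k(t)|^2\le e^{C\lambda_kt}|z_k(0)|^2.
\end{equation}

\begin{lemma}[Equipartition]\label{lem:equi}
If $u$ is a weak solution and $\lambda_k\ge1$, then
\begin{equation}\label{equi}
\int_0^t\lambda_k^{2\sigma}|z_k|^2\le C\left(\int_0^t\lambda_k^{2\sigma}p_k^2+|z_k(0)|^2+|z_k(t)|^2\right).
\end{equation}
If moreover $u$ is admissible and $\delta>0$, then
\begin{equation}\label{gain}
\int_0^t\sum_k\lambda_k^{2\sigma}|z_k|^2\le C.
\end{equation}
\end{lemma}

\begin{proof}
Dropping the index $k$, from \eqref{sys} we obtain
\[
\lambda^{2\sigma}cq^2=\lambda^{2\sigma}p^2-2\delta\lambda^{4\sigma-1}qp-\lambda^{2\sigma-1}(qp)'.
\]
Since $\lambda^{2\sigma-1}\le1$, the middle term is at most $\lambda^{2\sigma}(\mu_1q^2/2+2\delta^2p^2/\mu_1)$. Integration gives \eqref{equi}. Summing over $k$ and using \eqref{en} we obtain \eqref{gain}.
\end{proof}

\begin{prop}[Bound on the amplification]\label{prop:amp}
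Let $\delta>0$ and $\sigma>0$, and let $m$ be of class $C^{0,\beta}$, where we take $\beta=0$ if $\sigma=1/2$. Let $u$ be a global admissible solution, and let $T>0$. Then there is a bounded function $\omega$ on $[1,+\infty)$, tending to $0$ at infinity, such that
\begin{equation}\label{amp}
|z_k(t)|^2\le C|z_k(0)|^2\exp\left(-\kappa\lambda_k^{2\sigma}t+\omega(\lambda_k)\lambda_k^{1-2\sigma\beta}\right)
\end{equation}
whenever $\lambda_k\ge1$ and $t\in[0,T]$.
\end{prop}

\begin{proof}
For $h\in(0,1]$ set $\Omega(h):=\sup_{0\le\tau\le h}\int_0^T|c(t+\tau)-c(t)|\,dt$. We claim that
\begin{equation}\label{Omega}
\Omega(h)=o(h^{2\sigma\beta})\qquad\text{as }h\to0^+.
\end{equation}
For $\beta=0$ this is the continuity of translations in $L^1$. For $\beta>0$ we have $\sigma<1/2$. Since $|(q_k^2)'|\le\lambda_k|z_k|^2$, for $\tau\le h$ we find
\[
\int_0^T|x(t+\tau)-x(t)|\,dt\le\sum_k\min\{2,h\lambda_k\}\int_0^{T+1}|z_k|^2.
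\]
The quotient $h^{-2\sigma}\min\{2,h\lambda_k\}$ is at most $2\lambda_k^{2\sigma}$, and tends to $0$ with $h$. By \eqref{gain} and dominated convergence, the right-hand side is $o(h^{2\sigma})$. Now \eqref{Omega} follows from H\"older's inequality.

Fix $k$ with $\lambda:=\lambda_k\ge1$, drop the index, and set
\[
d:=\delta\lambda^{2\sigma-1},\qquad c_\lambda(t):=\lambda\int_t^{t+1/\lambda}c,\qquad F:=(p+dq)^2+(c_\lambda+d^2)q^2.
\]
Since $d\le\delta$ and $\mu_1\le c_\lambda\le C$, the energy $F$ is comparable with $|z|^2$. Almost everywhere we have
\begin{align*}
F'&=-2\delta\lambda^{2\sigma}(p^2+cq^2)+2\lambda(c_\lambda-c)qp+c_\lambda'q^2\\
&\le\left(-\kappa\lambda^{2\sigma}+C\lambda|c_\lambda-c|+C|c_\lambda'|\right)F.
\end{align*}
The integrals of $\lambda|c_\lambda-c|$ and of $|c_\lambda'|$ over $[0,T]$ are both at most $\lambda\Omega(1/\lambda)$. Hence \eqref{amp} follows from \eqref{Omega}.
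\end{proof}

\subsection{Energy flux and uniqueness}

For $\nu\ge1$ we set
\[
x_\nu:=\sum_{\lambda_k\le\nu}q_k^2,\quad
\Ham_\nu:=\sum_{\lambda_k\le\nu}p_k^2+M(x_\nu),\quad
G_\nu:=\sum_{\lambda_k\le\nu}\lambda_k|z_k|^2,\quad
E_\nu:=\sum_{\lambda_k>\nu}|z_k|^2.
\]
Every weak solution satisfies $|x_\nu'|\le G_\nu$ and
\begin{equation}\label{flux}
\Ham_\nu(t)+4\delta\int_0^t\sum_{\lambda_k\le\nu}\lambda_k^{2\sigma}p_k^2=\Ham_\nu(0)+\int_0^t\left(m(x_\nu)-c\right)x_\nu'.
\end{equation}

\begin{lemma}[Energy equality]\label{lem:equality}
Let $m$ be of class $C^{0,\beta}$, and let $4\alpha\beta\ge1-2\sigma$. If a weak solution is continuous in $V_\alpha$ on $[0,T]$, then it satisfies \eqref{en} with equality.
\end{lemma}

\begin{proof}
The trajectory is compact in $V_\alpha$. Hence $E_\nu=o(\nu^{-4\alpha})$ and $m(x_\nu)-c=o(\nu^{2\sigma-1})$ as $\nu\to+\infty$, uniformly in time. The last integral in \eqref{flux} is therefore $o(1)Y_\nu$, where $Y_\nu:=\int_0^T\sum_{\lambda_k\le\nu}\lambda_k^{2\sigma}|z_k|^2$. If $\sigma=0$, then $Y_\nu$ is bounded. If $\sigma>0$, then \eqref{flux} and \eqref{equi} give $Y_\nu\le C+o(1)Y_\nu$, so $Y_\nu$ is bounded again. We conclude by letting $\nu\to+\infty$ in \eqref{flux}.
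\end{proof}

\begin{prop}[Weak--strong uniqueness]\label{prop:uniq}
Let $m$ be locally Lipschitz. Let $u$ be a regular solution in $[0,T)$, where $T\le+\infty$, with data in $V_{(1-2\sigma)/4}$. Then every admissible solution $\hat u$ with the same data coincides with $u$ where both are defined.
\end{prop}

\begin{proof}
It is enough to prove that the two solutions agree for a short time. Indeed, if they agree on $[0,t_0)$, they have the same smooth state at $t_0$ by weak continuity. Since $u$ satisfies the energy equality, both remain admissible when restarted at $t_0$.

We first show that every admissible solution with these data satisfies
\begin{equation}\label{L1}
\int_0^\tau\sum_k\lambda_k|z_k|^2<+\infty\qquad\text{for some }\tau>0.
\end{equation}
For $\sigma=1/2$ this is \eqref{gain}, so let $\sigma<1/2$. We subtract \eqref{flux} from \eqref{en}, and observe that $\Ham-\Ham_\nu$ is comparable with $E_\nu$. We obtain
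\[
E_\nu(t)+\delta\int_0^t\sum_{\lambda_k>\nu}\lambda_k^{2\sigma}p_k^2\le CE_\nu(0)+C\int_0^tE_\nu G_\nu.
\]
By Gronwall's lemma, and by \eqref{equi} when $\sigma>0$, it follows that
\[
\int_0^t\sum_{\lambda_k>\nu}\lambda_k^{2\sigma}|z_k|^2\le CE_\nu(0)\exp\left(C\int_0^tG_\nu\right).
\]
Multiply by $\nu^{-2\sigma}$ and integrate over $\nu\in[\nu_0,\Lambda]$, where $\nu_0\ge1$. On the left, each frequency $\lambda_k\in(2\nu_0,\Lambda]$ receives a weight of at least $\lambda_k/2$. Therefore $y(t):=\int_0^tG_\Lambda$ satisfies
\[
y(t)\le C\nu_0t+Ce^{Cy(t)}\sum_{\lambda_k>\nu_0}\lambda_k^{1-2\sigma}|z_k(0)|^2.
\]
Choose $\nu_0$ so that the last term is at most $1/3$ when $y(t)\le1$, and then $\tau$ so that $C\nu_0\tau\le1/3$. By continuity $y<1$ on $[0,\tau]$. Letting $\Lambda\to+\infty$ we obtain \eqref{L1}.

The rest is the classical argument (compare \cite{ap}). Set
\[
G:=\sum_k(1+\lambda_k)\left(|z_k|^2+|\hat z_k|^2\right),\qquad
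F:=\sum_k\frac{(p_k-\hat p_k)^2+c(q_k-\hat q_k)^2}{1+\lambda_k}.
\]
By \eqref{L1}, $G$ is integrable near $0$, and $c$ is absolutely continuous there, with $|c'|\le CG$. The Cauchy--Schwarz inequality gives $|c-\hat c|\le C(FG)^{1/2}$. Differentiating each term of $F$, integrating and summing, we find
\[
F(t)\le C\int_0^t\left(GF+|c-\hat c|(FG)^{1/2}\right)\le C\int_0^tGF.
\]
Hence $F$ vanishes near $0$.
\end{proof}

\section{A system with three modes}\label{sec:three}

Let $L$ be a large number, let $a$ be a large even integer, and set
\[
\ep:=\frac{\pi}{La},\qquad\eta:=a\ep=\frac\pi L.
\]
We consider three modes $z_j=(q_j,p_j)$, with $j\in\{-,0,+\}$, which solve
\begin{equation}\label{three}
\dot q_j=\gamma_jp_j,\qquad\dot p_j=-\gamma_jc\,q_j-d_jp_j,\qquad c=m(x),\qquad x=|q|^2+b(s).
\end{equation}
Here the dot is the derivative with respect to the time $s$, $q=(q_-,q_0,q_+)$, $p=(p_-,p_0,p_+)$, and $\gamma_0=1$.

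A solution makes a \emph{return} in time $S$ if $x-1$ has exactly three zeros $0<S'<S$ in $[0,S]$, all of them simple, and is negative in $(0,S')$. We then denote by $B_\pm$ the fundamental matrices, from time $0$ to time $S$, of the linear equations for $z_\pm$ with the coefficient $c(s)$ of that solution.

\subsection{The piecewise linear model}

The \emph{model} is \eqref{three} with $\gamma_\pm=a^{\pm1}$, $d_j=0$, $b=0$, and
\[
m(x)=m_\infty(x):=\begin{cases}\ep^{-2}&\text{if }x<1,\\ \ep^2&\text{if }x>1.\end{cases}
\]
A time $\ep\phi$ spent in $\{x<1\}$ multiplies $z_j$ by $\Rin(\gamma_j\phi)$, and a time $\psi/\ep$ spent in $\{x>1\}$ multiplies it by $\Rout(\gamma_j\psi)$, where
\[
\Rin(\phi):=\begin{pmatrix}\cos\phi&\ep\sin\phi\\-\ep^{-1}\sin\phi&\cos\phi\end{pmatrix},\qquad
\Rout(\psi):=\begin{pmatrix}\cos\psi&\ep^{-1}\sin\psi\\-\ep\sin\psi&\cos\psi\end{pmatrix}.
\]
We always start with $|q|=|p|=1$ and $q_0>0>p_0$, so the initial state is determined by $z_-$ and $z_+$. The energy $|p|^2+\int_1^xm_\infty$ is then equal to $1$. In particular $x-1$ and $1-|p|^2$ have the same sign.

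Let $f(y):=\eta\sqrt{y(2-y)}/\sin(\eta y)$. As $L\to+\infty$, this function tends to $\sqrt{(2-y)/y}$ in $C^1$ near $y=1$. For large $L$ the numbers
\[
\zeta_-:=f\left(1-\tfrac1{2L}\right),\qquad\zeta_+:=f\left(1-\tfrac3{2L}\right)
\]
therefore satisfy $1/2<\zeta_-<\zeta_+<2$. We define three compact convex subsets of the plane:
\begin{align*}
D_-&:=\{(q,p):|p|\le2/L,\ |p-Lq|\le4/L^3\},\\
D_+&:=\{(q,p):|q|\le2a^{-3},\ |p|\le2a^{-3}\},\\
D_*&:=\{(q,p):aq\in[\zeta_-,\zeta_+],\ |p|\le1/a\}.
\end{align*}
Note that $|q|\le3/L^2$ in $D_-$. An initial state is a \emph{waiting state} if $z_-\in D_-$ and $z_+\in D_+$. It is a \emph{transfer state} if $z_-=0$ and $z_+\in D_*$.

\begin{prop}[Returns of the model]\label{prop:model}
There exists $L\ge7$ such that the following holds for all sufficiently large even $a$. The solution of the model issuing from a waiting or transfer state makes a return, with
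\begin{equation}\label{dur}
\ep<S<2La,\qquad\int_0^S(1+c)\,ds<4La.
\end{equation}
For a waiting state:
\begin{enumerate}
\item[(W1)] $q_0(S)p_0(S)<0$;
\item[(W2)] if $|p|\le|q|\ne0$ and $(\bar q,\bar p)=B_+(q,p)$, then $|\bar q|>a^2|q|$ and $|\bar p|<2|\bar q|/a$;
\item[(W3)] if $|q|\le|p|\ne0$ and $(\bar q,\bar p)=B_-^{-1}(q,p)$, then $|\bar p|>L^2|p|/2$ and $|\bar p-L\bar q|<2|\bar p|/L^2$.
\end{enumerate}
For a transfer state:
\begin{enumerate}
\item[(T1)] $q_+(S)p_+(S)<0$ and $0<p_0(S)<2/L$;
\item[(T2)] $q_0(S)<-1/4$ if $aq_+(0)=\zeta_-$, and $q_0(S)>1/4$ if $aq_+(0)=\zeta_+$.
\end{enumerate}
In (W2) and (W3), $(q,p)$ denotes a vector of the plane.
\end{prop}

\begin{proof}
Limits and $o(1)$ refer to $a\to+\infty$ with $L$ fixed, and are uniform in the initial state. The constants in $O(\cdot)$ are absolute, once $a$ is large in terms of $L$. We will find that the inner and outer phases end at angles $\phi\in(1,\pi)$ and $\psi\in(0,\pi)$. This gives \eqref{dur}, because $S=\ep\phi+\psi/\ep$ and the integral is at most $2\pi(\ep+1/\ep)$.

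\medskip\noindent\emph{Waiting states.}
Uniformly for $\phi,\psi\in[0,\pi]$ we have
\begin{equation}\label{slow}
\Rin(\phi/a)\to\begin{pmatrix}1&0\\-L\phi/\pi&1\end{pmatrix},\qquad
\Rout(\psi/a)\to\begin{pmatrix}1&L\psi/\pi\\0&1\end{pmatrix}.
\end{equation}
Consider the inner phase, as long as $\phi\le\pi$. Then $|z_-|=O(1/L)$ by \eqref{slow}, and $|z_+|=O(La^{-2})$. Hence, at any time when $x=1$,
\begin{equation}\label{cross}
|q_0|=1+O(L^{-2}),\qquad|p_0|=1+O(L^{-2}),\qquad\dot x=2q_0p_0+o(1).
\end{equation}
The vector $(q_0,\ep p_0)$ starts in the fourth quadrant and rotates clockwise by the angle $\phi$. By \eqref{cross} the solution cannot leave $\{x<1\}$ while $q_0p_0\le0$. It must leave before $p_0$ vanishes, since $p_0=0$ implies $|p|<1$. So it leaves transversally, with $q_0<0$ and $p_0<0$. By \eqref{cross}, at entry and at exit the vector makes an angle $\ep(1+O(L^{-2}))$ with the horizontal axis. Thus
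\[
\phi=\pi-2\ep\left(1+O(L^{-2})\right).
\]

By \eqref{slow} and the definition of $D_-$, at the exit $q_-=O(L^{-2})$ and $p_-=O(L^{-3})$. In the outer phase, as long as $\psi\le\pi$, we therefore have $|z_-|=O(L^{-2})$, $q_+=O(L^2/a)$ and $p_+=O(La^{-2})$. So \eqref{cross} still holds when $x=1$. Now $(\ep q_0,p_0)$ starts in the third quadrant and rotates clockwise by the angle $\psi$. The solution cannot re-enter $\{x<1\}$ while $q_0p_0\ge0$, and must do so before $q_0$ vanishes. Hence it re-enters transversally with $q_0<0<p_0$, which is (W1), and as before
\[
\psi=\pi-2\ep\left(1+O(L^{-2})\right).
\]

Since $a$ is even, $B_+=\Rout(-\psi')\Rin(-\phi')$, where both $\phi':=a(\pi-\phi)$ and $\psi':=a(\pi-\psi)$ are of the form $2\eta(1+O(L^{-2}))$. Thus $\ep^{-1}\sin\phi'$ and $\ep^{-1}\sin\psi'$ are of the form $2a(1+O(L^{-2}))$. The upper left entry of $B_+$ is $-4a^2(1+O(L^{-2}))$, the off-diagonal entries have modulus at most $5a/2$, and the last entry has modulus at most $2$. If $|p|\le|q|$ we obtain $|\bar q|\ge3a^2|q|$ and $|\bar p|\le3a|q|$. This proves (W2).

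By \eqref{slow}, $B_-^{-1}$ converges to the map given by $\bar q=q-Lp$ and $\bar p=p+L\bar q$. For this map, $|q|\le|p|$ implies $|\bar p|\ge(L^2-L-1)|p|$ and $|\bar p-L\bar q|=|p|$. So (W3) holds for the limit map, and therefore for large $a$.

\medskip\noindent\emph{Transfer states: inner phase.}
Here $z_-\equiv0$. Set $\zeta:=aq_+(0)$. Then $z_0(0)\to(1,-1)$, and along the inner flow
\[
p_0=-\ep^{-1}q_0(0)\sin\phi+p_0(0)\cos\phi,\qquad
p_+=-\zeta\eta^{-1}\sin(a\phi)+p_+(0)\cos(a\phi).
\]
We look for the first $\phi>0$ with $|p|=1$, in three ranges.
\begin{itemize}
\item For $\phi=\ep y$ with $y\in[0,3]$, the function $|p|^2$ tends in $C^1$ to $(1+y)^2+\zeta^2\eta^{-2}\sin^2(\eta y)$. The derivative of this limit is at least $2$. So the initial crossing is transversal, and $|p|>1$ for $y>0$.
\item For $\phi\in[3\ep,\pi-3\ep]$ we have $|p_0|\ge2-o(1)$.
\item For $\phi=\pi-\ep y$ with $y\in[0,3]$, since $a$ is even, $(p_0,p_+)$ tends in $C^1$ to $(1-y,\zeta\eta^{-1}\sin(\eta y))$. Hence $|p|^2-1$ tends in $C^1$ to
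\[
g(y):=y^2-2y+\zeta^2\eta^{-2}\sin^2(\eta y).
\]
\end{itemize}
For large $L$ the function $g$ is strictly convex on $[0,3]$, with $g(0)=0$, $g'(0)<0$ and $g(3)>0$. It has exactly one zero $y(\zeta)\in(0,3)$. This zero is simple, decreases with $\zeta$, and solves $f(y)=\zeta$. By the choice of $\zeta_\pm$, the number
\[
\xi:=L\left(1-y(\zeta)\right)-1
\]
lies in $[-1/2,1/2]$, and equals $\pm1/2$ for $\zeta=\zeta_\pm$. We conclude that the solution leaves $\{x<1\}$ transversally at $\phi=\pi-\ep(y(\zeta)+o(1))$, in a state $z^e$ such that
\[
z_0^e\to\left(-1,\frac{1+\xi}L\right),\qquad z_+^e\to(0,v),\qquad v:=\sqrt{1-\frac{(1+\xi)^2}{L^2}}\ge\frac12.
\]

\medskip\noindent\emph{Transfer states: outer phase.}
Set $\chi:=a\psi$. Along the outer flow
\[
q_0=q_0^e\cos(\chi/a)+\ep^{-1}p_0^e\sin(\chi/a),\qquad q_+=q_+^e\cos\chi+\ep^{-1}p_+^e\sin\chi.
\]
Again there are three ranges.
\begin{itemize}
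\item For $\chi=\ep y$ with $y\in[0,3]$, the function $x$ tends in $C^2$ to $1+v^2y^2$. So $x$ is convex in $y$. It starts from $1$ with positive derivative, and hence $x>1$ for $y>0$.
\item For $\chi\in[3\ep,\pi-3\ep]$ we have $q_+\ge3v-o(1)>1$.
\item For $\chi=\pi-\ep y$ with $y\in[0,3]$, the pair $(q_0,q_+)$ tends in $C^1$ to $(\xi,vy)$. So $x$ crosses the value $1$ transversally, at $y=\sqrt{1-\xi^2}/v+o(1)$.
\end{itemize}
The return is thus completed, with
\[
z_0(S)\to\left(\xi,\frac{1+\xi}L\right),\qquad z_+(S)\to\left(\sqrt{1-\xi^2},-v\right).
\]
This proves (T1) and (T2).
\end{proof}

\subsection{Passing to a smooth nonlinearity}

\begin{prop}[Persistence]\label{prop:pers}
Let $L$ and $a$ be as in Proposition~\ref{prop:model}. There exist $n$ and $\varrho\in(0,1)$ with the following property. Consider \eqref{three} with $m=m_n$ given by \eqref{mn}, with $b\in C^1([0,2La])$ nonnegative, and with
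\[
|\gamma_\pm-a^{\pm1}|\le\varrho,\qquad0\le d_j\le\varrho,\qquad b+|\dot b|\le\varrho.
\]
Assume that $x(0)=1$, and that the initial state is within distance $\varrho$ of a waiting or transfer state $Z$. Then the solution makes a return, it satisfies all the conclusions of Proposition~\ref{prop:model} for $Z$, and
\begin{equation}\label{TV}
\int_0^S\frac{|\dot c|}c\,ds\le13\log(1/\ep).
\end{equation}
\end{prop}

\begin{proof}
Otherwise there is a counterexample for each $n\ge2$ with $\varrho=1/n$. Since $\ep^2\le m_n\le\ep^{-2}$, these solutions are bounded and equi-Lipschitz on $[0,2La]$. Along a subsequence they converge uniformly. We may assume that the states $Z$ are all of the same type and converge to a state of that type. If (T2) is the conclusion that fails, we may also assume that they all correspond to the same endpoint $\zeta_\pm$. Because $\dot x=2\sum\gamma_jq_jp_j+\dot b$, the functions $x$ converge in $C^1$.

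Away from $x=1$ we have $m_n\to m_\infty$ and $m_n'\to0$ uniformly. The limit therefore solves the model wherever $x\ne1$, and satisfies $\dot x=2\sum\gamma_jq_jp_j$ everywhere. The crossings in Proposition~\ref{prop:model} are transversal. Following them one at a time, we see that the limit coincides with the solution of the model until slightly after its return time.

By $C^1$ convergence, for large $n$ our solutions make a return too, and their return times and final states converge. The coefficients $c$ converge boundedly almost everywhere, so the matrices $B_\pm$ converge as well. All the conclusions of Proposition~\ref{prop:model} are strict inequalities, and in (W2) and (W3) it suffices to test a compact set of unit vectors. Hence they hold for large $n$.

Finally, fix neighborhoods of the three crossings in which $\dot x$ stays away from $0$. In each of them $c$ is monotone, and contributes at most $4\log(1/\ep)$ to \eqref{TV}. Outside them $\dot c\to0$ uniformly. So \eqref{TV} also holds for large $n$, a contradiction.
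\end{proof}

\section{Cascades with finitely many modes}\label{sec:cascade}

Fix $\theta\in[1/2,1)$ and $L$ as in Proposition~\ref{prop:model}. Choose an even $a$ so large that the proposition applies, that $\ep^{-17/2}\le a^9$, and that
\begin{equation}\label{Sigma}
\Sigma:=\sum_{i\ge1}(2/a)^{i(1-\theta)}\le\frac1{54L}.
\end{equation}
Take $n$ and $\varrho$ from Proposition~\ref{prop:pers}, and set $m:=m_n$. This nonlinearity depends only on $\theta$.

In this section $\{\lambda_k\}_{k\ge1}$ is any positive sequence such that
\begin{equation}\label{ratio}
|\lambda_{k+1}/\lambda_k-a|\le\varrho\qquad\forall k\ge1.
\end{equation}
In particular $a/2\le\lambda_{k+1}/\lambda_k\le2a$. We set
\[
N_k:=\lceil\lambda_k^\theta\rceil,\qquad r_k:=\exp\left(-\lambda_k^\theta/(2a)\right).
\]

\begin{prop}[Finite cascades]\label{prop:casc}
Let $\delta\ge0$ and $0\le2\sigma<1-\theta$. If $\lambda_1$ is large enough, then for every $K\ge2$ there exist a solution $(z_1,\dots,z_K)$ of \eqref{sys} and times $0=t_1<\dots<t_K\le1$ such that, for all $k<K$ and $t\in[t_k,t_{k+1}]$,
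\begin{gather}
t_{k+1}-t_k\ge\ep/\lambda_k,\label{c1}\\
|z_j(t)|\le a^9r_j\quad\text{if }|j-k|\ge2,\label{c2}\\
3/4\le\textstyle\sum_j|z_j(t)|^2\le4\ep^{-2}.\label{c3}
\end{gather}
\end{prop}

\begin{proof}
All the largeness conditions on $\lambda_1$, and all the constants $C$, will be independent of $K$. We use that $N_k+1\le3\lambda_k^\theta$ when $\lambda_1\ge1$. We also use that, as $\lambda_1\to+\infty$,
\begin{equation}\label{small}
\sum_k\lambda_k^{\theta+2\sigma-1}\to0,\qquad\sum_k(1+\lambda_k)r_k^2\to0.
\end{equation}

\medskip\noindent\emph{Nodes and steps.}
A \emph{node} is a pair $(k,i)$ with $1\le k\le K$ and $0\le i\le N_k$. We call $k$ its \emph{stage}, and order the nodes lexicographically. The passage from a node to the next one is a \emph{step}. It is a waiting step if $i<N_k$, and a transfer step if $i=N_k$.

Let $h_0\in[3/4,1)$, to be chosen. To the node $(k,i)$ we attach the variables $h$ and $z_j$, for $1\le j\le K$ with $j\ne k$, subject to the constraints
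\begin{itemize}
\item $h\in[h_0,1]$, and $|z_j|\le r_j$ for $|j-k|\ge2$;
\item $z_{k-1}\in D_-$ and $z_{k+1}\in D_+$, if $i<N_k$;
\item $|z_{k-1}|\le r_{k-1}$ and $z_{k+1}\in D_*$, if $i=N_k$.
\end{itemize}
Constraints on the missing modes $0$ and $K+1$ are omitted, and these modes are regarded as zero. The variables of all the nodes form a point $X$ of a compact convex set $\mathbb X$ in a finite-dimensional space. At each node we complete the state by setting
\begin{equation}\label{complete}
q_k:=\Big(1-\sum_{j\ne k}q_j^2\Big)^{1/2},\qquad p_k:=-\Big(h-\sum_{j\ne k}p_j^2\Big)^{1/2}.
\end{equation}
Then $x=1$, and the nonincreasing energy $\sum p_j^2+\int_1^xm$ equals $h$. In particular the solution of \eqref{sys} issuing from this state satisfies the upper bound in \eqref{c3}.

\medskip\noindent\emph{Every step is a return.}
We follow this solution in the time $s=\lambda_kt$. The modes $k-1$, $k$, $k+1$ solve \eqref{three} with
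\[
\gamma_j=\lambda_j/\lambda_k,\qquad d_j=2\delta\lambda_j^{2\sigma}/\lambda_k,\qquad b=\sum_{|j-k|\ge2}q_j^2.
\]
Set $U:=\sum_{|j-k|\ge2}(1+\gamma_j)|z_j|^2$, so that $b+|\dot b|\le U$. As long as $U\le1$ we have $|\dot c|\le C$. Moreover, for every $j$,
\begin{equation}\label{Ej}
\frac d{ds}\left(p_j^2+cq_j^2\right)=\dot c\,q_j^2-2d_jp_j^2.
\end{equation}
Hence $U\le CU(0)$ on $[0,2La]$, provided that $U(0)$ is small enough. By \eqref{small}, $U(0)$ is as small as we wish when $\lambda_1$ is large. The same is true for $r_{k-1}$, and for the $d_j$ of the three central modes.

We fix $h_0$ close to $1$, and then take $\lambda_1$ large. Proposition~\ref{prop:pers} now applies to every step and every $X\in\mathbb X$, with a waiting state for waiting steps and a transfer state for transfer steps. We stop the solution at its return time. Since the crossings are transversal, this arc depends continuously on $X$.

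The arc lasts at most $2La/\lambda_k$ in the original time. By \eqref{small} we may assume that the durations of all the arcs add up to at most $1$. The energy lost along the arc is
\[
\ell=4\delta\lambda_k^{2\sigma-1}\int_0^S\sum_j\gamma_j^{2\sigma}p_j^2\,ds\le C\delta\lambda_k^{2\sigma-1}.
\]
By \eqref{small} again, we may assume that all the losses add up to at most $1-h_0$.

Let $B_j$ be the fundamental matrix of the linear equation for $z_j$ along the arc, and let $\Delta t$ be the duration of the arc. From \eqref{Ej}, \eqref{TV} and $\ep^2\le c\le\ep^{-2}$, every solution of this linear equation satisfies
\begin{equation}\label{crude1}
|z_j(s)|\le a^9|z_j(0)|\quad\forall s\in[0,S],\qquad\text{and moreover}\qquad\|B_j^{-1}\|\le a^9\exp\left(2\delta\lambda_j^{2\sigma}\Delta t\right).
\end{equation}
From $\frac d{ds}|z_j|^2\le\gamma_j(1+c)|z_j|^2$ and \eqref{dur} we also obtain
\begin{equation}\label{crude2}
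\|B_j\|\le\exp\left(2La\,\lambda_j/\lambda_k\right).
\end{equation}

\medskip\noindent\emph{The fixed point map.}
Given $X\in\mathbb X$, we compute all its arcs, with their losses and matrices. We then define a new point $\Phi(X)$, whose coordinates carry a tilde.

(a) \emph{Energy.} We set $\tilde h=1$ at the first node, and subtract the loss $\ell$ at each step. Then $\tilde h\in[h_0,1]$ at every node.

(b) \emph{Modes after their turn.} Let $1\le j\le K-1$, and let $(q_j^*,p_j^*)$ be the final value of $z_j$ on the transfer arc issuing from $(j,N_j)$. At the nodes of the stages $k\ge j+1$, we let $\tilde z_j$ be the solution of the recursion $\tilde z_j^{\,\rm next}=B_j\tilde z_j$ such that
\[
\tilde q_j=0\ \text{ at }(j+1,N_{j+1}),\qquad\tilde p_j=p_j^*\ \text{ at }(j+1,0).
\]
The cone reached in (W3) is contained in $\{|q|\le|p|\}$, so (W3) can be iterated backwards along stage $j+1$. It shows that this solution exists and is unique. Since $|p_j^*|<2/L$ by (T1), it also shows that $\tilde z_j\in D_-$ at the nodes $(j+1,i)$ with $i<N_{j+1}$, and that
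\[
|\tilde z_j|\le(L^2/2)^{-N_{j+1}}\le e^{-3N_{j+1}}\quad\text{at }(j+1,N_{j+1}).
\]
By \eqref{crude2} and \eqref{Sigma}, the logarithm of the growth in all the later steps is at most
\[
4L+6La\,\lambda_j\sum_{k\ge j+2}\lambda_k^{\theta-1}\le4L+12L\Sigma N_{j+1}\le2N_{j+1},
\]
when $\lambda_1$ is large. So $|\tilde z_j|\le e^{-N_{j+1}}\le r_j$ from the node $(j+1,N_{j+1})$ onwards.

We define the mismatch
\[
w_j:=q_j^*-\tilde q_j\big|_{(j+1,0)}.
\]
Let $\zeta_j\in[\zeta_-,\zeta_+]$ be the value of $aq_{j+1}$ at the node $(j,N_j)$ of $X$. Since $|\tilde q_j|\le3/L^2<1/4$ in $D_-$, property (T2) gives
\begin{equation}\label{sign}
w_j<0\ \text{ if }\zeta_j=\zeta_-,\qquad w_j>0\ \text{ if }\zeta_j=\zeta_+.
\end{equation}
Let $\tilde\zeta_j$ be the point of $[\zeta_-,\zeta_+]$ closest to $\zeta_j-w_j$.

(c) \emph{Modes before their turn.} Let $2\le j\le K$. At the nodes of the stages $k\le j-1$, we let $\tilde z_j$ be the solution of the same recursion such that
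\[
\tilde p_j=0\ \text{ at }(j-1,0),\qquad a\tilde q_j=\tilde\zeta_{j-1}\ \text{ at }(j-1,N_{j-1}).
\]
Iterating (W2) along stage $j-1$, we see that this solution exists and is unique. It lies in $D_*$ at $(j-1,N_{j-1})$ and in $D_+$ at the other nodes of that stage. Moreover $|\tilde z_j|\le a^{-2N_{j-1}}$ at $(j-1,0)$. Since $\theta\ge1-\theta$, the number of earlier steps is at most $3\Sigma\lambda_{j-1}^\theta\le N_{j-1}/18$. By \eqref{crude1}, at all the earlier nodes
\[
|\tilde z_j|\le a^{-3N_{j-1}/2}\exp\left(2\delta\lambda_j^{2\sigma}\right)\le e^{-N_{j-1}}\le r_j.
\]
Here we used that $N_{j-1}\ge\lambda_j^\theta/(2a)$, that $2\sigma<\theta$, and that $\lambda_1$ is large.

Thus $\Phi$ is a continuous map from $\mathbb X$ to $\mathbb X$. By Brouwer's theorem it has a fixed point $X$.

\medskip\noindent\emph{Joining the arcs.}
At the fixed point $\tilde\zeta_j=\zeta_j$. If $w_j>0$ this forces $\zeta_j=\zeta_-$, and if $w_j<0$ it forces $\zeta_j=\zeta_+$. Both cases contradict \eqref{sign}, so $w_j=0$ for every $j$.

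Consider an arc, and let $k$ be the stage of the next node. By (a), (b), (c) and the vanishing of the mismatches, the final energy of the arc and the final values of all $z_j$ with $j\ne k$ are those of the next node. At the end of the arc $x=1$, and $q_kp_k<0$ by (W1) or (T1). So the final value of $z_k$ is given by \eqref{complete}, up to a sign. System \eqref{sys} is invariant under the change $z_k\mapsto-z_k$ of any single mode. After such changes the arcs join into one solution.

Let $t_k$ be the time at which this solution reaches the node $(k,0)$. Then \eqref{c1} follows from \eqref{dur}, and \eqref{c2} follows from the constraints and \eqref{crude1}. The energy is always at least $h_0\ge3/4$. So at each time either $x\ge1$ or $\sum p_j^2\ge3/4$, which is the lower bound in \eqref{c3}.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

\subsection*{Proof of Theorem~\ref{thm:reg}}

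\topic{Existence}
Project the data on the first $K$ eigenvectors. The resulting finite system \eqref{sys} has a solution by Peano's theorem. It satisfies the energy equality, so it is global, and \eqref{low} and \eqref{gain} hold uniformly in $K$. Along a subsequence, each component converges locally uniformly in time.

By \eqref{gain}, the frequencies $\lambda_k>\Lambda$ contribute at most $C\Lambda^{-2\sigma}$ to $\int_0^Tx$. By \eqref{low} and dominated convergence, the contribution to $x$ of the other frequencies converges uniformly. Hence $x$, and then $c$, converge in $L^1(0,T)$ for every $T$. The limit is a weak solution, and it satisfies \eqref{en} by Fatou's lemma.

\topic{Regularity}
Let $u$ be a global admissible solution. In case (1) we have $1-2\sigma\beta\le2\sigma$, and this remains true if we replace $\beta$ with $0$ when $\sigma=1/2$. For $0<t_0\le t\le T$, estimates \eqref{amp} and \eqref{low} then give
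\[
|z_k(t)|^2\le C(t_0,T)\,|z_k(0)|^2\exp\left(-\kappa t_0\lambda_k^{2\sigma}/2\right).
\]
In case (2) they give, for every $r>0$ and $t\in[0,T]$,
\[
|z_k(t)|^2\le C(r,T)\,|z_k(0)|^2\exp\left(r\lambda_k^{1-2\sigma\beta}\right).
\]
In both cases $(u,u')$ is continuous in every $V_\alpha$ for $t>0$. We can therefore differentiate $\Ham$, and the energy equality holds between any two positive times.

As $t\to0^+$, weak continuity gives $\liminf|u'(t)|\ge|u_1|$ and $\liminf x(t)\ge x(0)$, while \eqref{en} gives $\limsup\Ham(t)\le\Ham(0)$. Since $M$ is strictly increasing, $|u'(t)|\to|u_1|$ and $x(t)\to x(0)$. So $(u,u')$ is strongly continuous in $V_0$ at $t=0$, and the energy equality holds from time $0$. This proves (1) and (2).

\topic{Uniqueness}
Statement (3) now follows from Proposition~\ref{prop:uniq}.\qed

\subsection*{Proof of Theorem~\ref{thm:blow}}

Let $m$, $a$ and $\varrho$ be as in section~\ref{sec:cascade}. By the assumption on $A$, we can select eigenvalues $\lambda_1^2<\lambda_2^2<\dots$ satisfying \eqref{ratio}, with $\lambda_1$ as large as we wish. We require that Proposition~\ref{prop:casc} applies and that $a^{18}\sum r_j^2\le1/4$. All the components along the other eigenvectors are set to zero.

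Let $z^K$ and $t_k^K$ be given by Proposition~\ref{prop:casc}. By \eqref{c3} each component is bounded and Lipschitz, uniformly in $K$. We choose a subsequence along which $t_k^K\to t_k$ for every $k$. By \eqref{c1} the times $t_k$ increase strictly to some $T\in(0,1]$. Along a further subsequence, each $z_j^K$ converges to some $z_j$, uniformly on compact subsets of $[0,T)$.

By \eqref{c2} we have $|z_j^K|\le a^9r_j$ on $[0,t_k^K]$ for all $j\ge k+1$. Hence $x$ converges locally uniformly in $[0,T)$, and the limit solves \eqref{sys} and satisfies \eqref{c2} and \eqref{c3}. Moreover, the series
\[
\sum_j\exp\left(\lambda_j^\theta/(2a)\right)|z_j(t)|^2
\]
converges uniformly on compact subsets of $[0,T)$. We have thus obtained a regular solution with values in $\mathcal G_\theta$, which proves (1).

For $k\ge2$ and $t\in[t_k,t_{k+1}]$, estimates \eqref{c2} and \eqref{c3} give
\[
|z_{k-1}(t)|^2+|z_k(t)|^2+|z_{k+1}(t)|^2\ge\frac12.
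\]
This excludes convergence in $V_0$ as $t\to T^-$. It also shows that $\sum_j\lambda_j^{4\alpha}|z_j(t)|^2\ge\lambda_{k-1}^{4\alpha}/2$ in the same interval. This proves (2). Statement (3) follows from Proposition~\ref{prop:uniq}.\qed

\subsection*{Proof of Corollary~\ref{cor}}

Let $2\sigma(1+\beta)\ge1$, and let $u$ be the local solution on $[0,T]$ given by Theorem~\ref{thmA}. It satisfies the energy equality by Lemma~\ref{lem:equality}. Continuing it with an admissible solution issuing from $(u(T),u'(T))$, we obtain a global admissible solution. By Theorem~\ref{thm:reg} this solution is continuous in $V_\alpha$ for all $t>0$, and we already know that it is so at $t=0$.

If $\sigma<1/4$, take $m$ and the data from Theorem~\ref{thm:blow} with $\theta=1/2$. A global solution which is continuous in $V_\alpha$, with $4\alpha\beta\ge1-2\sigma$, would be admissible by Lemma~\ref{lem:equality}. This contradicts statement (3) of that theorem.\qed

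{\small
\begin{thebibliography}{99}

\bibitem{ap} \textsc{A.~Arosio, S.~Panizzi}; On the well-posedness of the Kirchhoff string. \emph{Trans.\ Amer.\ Math.\ Soc.} \textbf{348} (1996), 305--330.

\bibitem{bernstein} \textsc{S.~Bernstein}; Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles. \emph{Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.} \textbf{4} (1940), 17--26.

\bibitem{ckv} \textsc{L.~Campos, R.~Killip, M.~Vi\c san}; Existence and equicontinuity of solutions to the Kirchhoff--Pohozaev wave equation. Preprint \texttt{arXiv:2608.25047}.

\bibitem{dgcs} \textsc{F.~Colombini, E.~De Giorgi, S.~Spagnolo}; Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps. \emph{Ann.\ Scuola Norm.\ Sup.\ Pisa Cl.\ Sci.\ (4)} \textbf{6} (1979), 511--559.

\bibitem{gg:qa} \textsc{M.~Ghisi, M.~Gobbino}; Kirchhoff equations from quasi-analytic to spectral-gap data. \emph{Bull.\ Lond.\ Math.\ Soc.} \textbf{43} (2011), 374--385.

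\bibitem{gg:lin} \textsc{M.~Ghisi, M.~Gobbino}; Linear hyperbolic equations with time-dependent propagation speed and strong damping. \texttt{arXiv:1408.3499}.

\bibitem{gg:strong} \textsc{M.~Ghisi, M.~Gobbino}; Kirchhoff equations with strong damping. \texttt{arXiv:1408.3908}.

\bibitem{gg:gap} \textsc{M.~Ghisi, M.~Gobbino}; Global solutions to the Kirchhoff equation with spectral gap data in the energy space. \texttt{arXiv:2208.05400}.

\bibitem{gg:road} \textsc{M.~Ghisi, M.~Gobbino}; A road map to the blow-up for a Kirchhoff equation with external force. \emph{Nonlinearity} \textbf{37} (2024), 015012.

\bibitem{gg:bill} \textsc{M.~Ghisi, M.~Gobbino}; Billiards, refraction, and blow-up for Kirchhoff equations. Preprint \texttt{arXiv:2609.14502}.

\bibitem{mm} \textsc{L.~A.~Medeiros, M.~Milla Miranda}; On a nonlinear wave equation with damping. \emph{Rev.\ Mat.\ Univ.\ Complut.\ Madrid} \textbf{3} (1990), 213--231.

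\bibitem{nishihara} \textsc{K.~Nishihara}; On a global solution of some quasilinear hyperbolic equation. \emph{Tokyo J.\ Math.} \textbf{7} (1984), 437--459.

\bibitem{nishihara:strong} \textsc{K.~Nishihara}; Degenerate quasilinear hyperbolic equation with strong damping. \emph{Funkcial.\ Ekvac.} \textbf{27} (1984), 125--145.

\bibitem{poho} \textsc{S.~I.~Pohozaev}; The Kirchhoff quasilinear hyperbolic equation. \emph{Differentsial'nye Uravneniya} \textbf{21} (1985), 101--108.

\bibitem{zg} \textsc{P.~Zgliczy\'nski, M.~Gidea}; Covering relations for multidimensional dynamical systems. \emph{J.\ Differential Equations} \textbf{202} (2004), 32--58.

\end{thebibliography}
}
\end{document}
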